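\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RRR}{{\mathbb R}}
\newcommand{\CCC}{{\mathbb C}}
\newcommand{\PPP}{{\mathbb P}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\II}{{\rm II}}
\newcommand{\Sym}{{\mathfrak S}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{predl}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}

\title{Perfect imaging by finitely many mirrors and lenses: an impossibility theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Can finitely many reflecting and refracting surfaces, separating homogeneous media in $\RRR^3$, form a perfectly sharp real image of a piece of a surface? We prove that they cannot, provided that each of them is a flat mirror or has nonzero Gaussian curvature. The surfaces are only assumed smooth. Their number and the refractive indices are arbitrary, the object and the image may be flat or curved, and the field and the aperture may be as small as one likes. More precisely, in every perfect system of this kind the optical length from the object to the image is zero, and the image is similar to the object to infinite order. Consequently, such surfaces make neither a perfect camera nor a perfect magnifying telescope.
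\end{abstract}

\begin{quote}
{\small {\bf Mathematics subject classifications:} 78A05, 37C83, 12H05}
\end{quote}
\begin{quote}
{\small {\bf Key words and phrases:} geometrical optics, perfect imaging, freeform surfaces, billiards, differential fields}
\end{quote}

\section{Introduction}

The first thing asked of an optical instrument is that it be sharp: the rays leaving a point of the object should meet again at a point of the image. In practice this is achieved approximately, and the approximation is improved by adding surfaces and by giving them more complicated shapes. We ask whether this process can ever end with an exact solution.

A single beam of light is easy to control. Plakhov, Tabachnikov and Treschev \cite{PTT} proved that any diffeomorphism between two parallel beams in $\RRR^3$ is realized by at most six reflections. They also asked which symplectic transformations of the whole space of rays are produced by finitely many mirrors; the question is repeated in the recent list \cite{Open}. Imaging is the classical instance of this question, since it requires the simultaneous control of a two-parameter family of beams.

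The laws of Hamiltonian optics do not forbid a perfect image of a surface. The theorems of Maxwell and Carath\'eodory restrict the imaging of three-dimensional regions, and of surfaces whose tangent rays pass through the instrument; see \cite{Ca} and \cite[Section 4.2]{BW}. Media of continuously varying index, such as Maxwell's fish eye and the Luneburg lens, do form perfect real images \cite{Tyc}. With homogeneous media, a flat mirror and a refracting sphere form perfect images, but virtual ones.

It has long been expected that finitely many surfaces cannot form a perfect real image; see the discussion in \cite{WMB}. The reason is a count of parameters: finitely many functions of two variables must satisfy an equation in four variables. This is not a proof, as the refracting sphere shows, and we know of no proof in the literature for an arbitrary number of freeform surfaces. We give one for smooth surfaces of nonzero Gaussian curvature, together with flat mirrors. Flat refracting faces and curved developable surfaces are not covered.

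The theorem is stated in Section \ref{s:perfect}. Its proof rests on the following idea. Tracing a ray means solving an equation at each surface, for the point of incidence or for the refracted direction. We show that, apart from explicit coincidences among confocal quadrics and repeated surfaces, these equations are independent in the sense of Galois theory. A perfect system therefore stays perfect when one root is replaced by another, and near a grazing ray this is impossible.

Section \ref{s:one} contains the geometry of one surface. In Section \ref{s:chain} we attach a chain of fields to an optical system and prove the independence statement. The theorem and its corollaries are derived in Section \ref{s:proof}, and Section \ref{s:open} lists some questions. Two computations with quadrics are left to the Appendix.

Let us mention the closest work. Finitely many object points can be imaged by the simultaneous multiple surface method \cite{SMS}. Hicks, Rody and Wright \cite{HRW} gave numerical evidence that two mirrors cannot image three points. Glutsyuk \cite{Gl2} proved that compositions of reflections and their inverses approximate Hamiltonian maps of rays.

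A billiard with an open set of periodic orbits images a surface onto itself, so our problem is related to Ivrii's conjecture. Complex methods for that conjecture were developed by Glutsyuk \cite{Gl1}. Its planar case is the subject of the recent preprint \cite{Iv}, on which we do not rely.

Two ideas below are borrowed. The pair of involutions at a grazing ray comes from Melrose \cite{Me}, and Lemma \ref{l:berger} is a version of Berger's argument on caustics \cite{Be}.

\section{Perfect systems}\label{s:perfect}

An {\it optical system} consists of $C^\infty$ surfaces $S_0,\dots,S_{k+1}$ in $\RRR^3$ and positive numbers $n_0,\dots,n_k$, the refractive indices. We call $S_0$ the object and $S_{k+1}$ the image.

A {\it ray} consists of points $x_i\in S_i$ and momenta $P_0,\dots,P_k$, where $|P_i|=n_i$, the vector $P_i$ is transverse to $S_i$ and $S_{i+1}$, and
$$
x_{i+1}-x_i=l_iP_i/n_i,\qquad 0\ne P_i-P_{i-1}\perp T_{x_i}S_i .
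$$
For $1\le i\le k$, the surface $S_i$ is a mirror if $n_i=n_{i-1}$, and it refracts otherwise. The ray is {\it real} if all $l_i>0$. We allow $l_i\le0$ as well, in order to include virtual objects and images. The {\it optical length} is $L=\sum n_il_i$.

The rays close to a given one form a four-parameter family. The system is {\it perfect} if, in this family, $x_{k+1}$ depends only on $x_0$. It is {\it formally perfect} at the given ray if the derivatives of $x_{k+1}$ along the subfamilies $x_0={\rm const}$ vanish there to infinite order.

Here are two examples. A flat mirror takes any surface to its mirror image, and $l_1=-l_0$. A sphere of radius $R$ between media of indices $n_0$ and $n_1$ takes the concentric sphere of radius $Rn_1/n_0$ to that of radius $Rn_0/n_1$, and $n_1l_1=-n_0l_0$. In both cases $L=0$.

\begin{theorem}[Imaging Theorem]\label{t1}
Let an optical system be formally perfect at some ray. Assume that each $S_i$, $1\le i\le k$, is a flat mirror or has nonzero Gaussian curvature at $x_i$. Then

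(a) the optical length of the ray is zero; in particular, the ray is not real;

(b) there is a similarity $\Phi$ of $\RRR^3$ such that $x_{k+1}=\Phi(x_0)$ to infinite order at the ray.
\end{theorem}

Thus, along every real ray, some aberration of finite order survives.

\subsection{Fields attached to a surface}

From now on $x_i$ and $P_i$ denote Taylor series in four real parameters $s_1,\dots,s_4$. Let $\Omega$ be an algebraic closure of the fraction field of $\CCC[[s_1,\dots,s_4]]$. The derivations $\partial/\partial s_j$ extend to $\Omega$, with constants $\CCC$. Their $\Omega$-linear combinations are called {\it tangent vectors}. The scalar product is extended bilinearly. The form $dP_i\wedge dx_i$ is symplectic and does not depend on $i$, and
\begin{equation}\label{dL}
dL=P_k\cdot dx_{k+1}-P_0\cdot dx_0 .
\end{equation}

A subfield is {\it differential} if it contains four elements with independent differentials and is closed under the corresponding partial derivatives. Its algebraic extensions are then differential too. We use two standard facts about commuting derivations \cite[Chapter II, \S1]{Ko}.
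\begin{itemize}
\item Finitely many elements are linearly dependent over the constants if and only if their full Taylor expansions are linearly dependent (the Wronskian criterion).
\item A field stable under the derivations is linearly disjoint, over its own constants, from the constants of any extension.
\end{itemize}
Two extensions of a field are {\it free} if they are algebraically independent over it. Two differential extensions always have a free differential compositum: divide their tensor product by a minimal prime ideal. We write $a\equiv b$ in a field if $a/b$ is a square there, and then call $a$ and $b$ {\it equivalent}.

Let $x\in S$ be one of the points $x_i$, and let $\ell$ be an adjacent line of the ray, with direction $u\in\PPP^2$. Lines are not oriented unless we say so. We introduce three fields:
\begin{itemize}
\item $F$ is the field of rational functions of $\ell$;
\item $K_x$ is generated over $\CCC$ by $x$ and by all derivatives, at $x$, of a function whose graph is $S$;
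\item $E=K_x(u)$, a differential field containing $F$.
\end{itemize}
Write $x=(z+tv,t)$, where $z,v\in\Omega^2$ are the coordinates of $\ell$. The plane $\ker dx$, called the {\it pencil at $x$}, is spanned by $\delta_j=\partial/\partial v_j-t\,\partial/\partial z_j$. In particular,
\begin{equation}\label{shock}
\partial t/\partial v_j=t\,\partial t/\partial z_j,\qquad j=1,2.
\end{equation}
The $\delta_j$ annihilate $K_x$, so $E$ is the function field of $\PPP^2$ over $K_x$. Formal perfection means that $\ker dx_0=\ker dx_{k+1}$.

We call $S$ {\it algebraic} if $x$ satisfies a polynomial equation over $\CCC$, and then identify $S$ with the irreducible projective surface so defined. In this case $E/F$ has degree $d=\deg S$. Its Galois closure $\tilde E$ has the symmetric group $\Sym_d$, by the uniform position theorem \cite[Chapter III, \S1]{ACGH}. Otherwise $S$ is {\it transcendental}, and $t$ is transcendental over $F$.

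A surface is {\it curved} if it comes from a real germ of nonzero Gaussian curvature. By a {\it quadric} we mean a curved one.

\begin{lemma}\label{l:tr}
Let $S$ be transcendental.

(a) Let $M\subset\Omega$ be a differential field containing $F$. Either $E$ is algebraic over $M$, or $E$ is linearly disjoint over $F$ from the algebraic closure of $M$.

(b) If $x'\neq x$ is the point of another surface on $\ell$, then $x$ is not algebraic over $K_{x'}(u)$.

(c) If $S$ is curved, its tangent lines satisfy no algebraic equation over $\CCC$.
\end{lemma}

\begin{proof}
(a) We may take $M$ algebraically closed. If $t\in M$, then $E\subset M$. Let $t\notin M$. The field $M(t)$ is stable under $\delta_1,\delta_2$; let $C$ be its subfield of $\delta$-constants. Then $K_x$ and $M(t)$ will be linearly disjoint over $\CCC(x)$, which implies the claim, once we show that $C=\CCC(x)$.

Regard $t$ as a fifth independent variable, and use $(x,v)$ as coordinates on $M(t)$. Then $\delta_j=\partial/\partial v_j$, and $C$ is stable under $\partial/\partial x$. Let $w\in C$, and let $W\in C[[Y_1,Y_2,Y_3]]$ be its Taylor series in $x$. Since $w$ is rational in $t$, the homogeneous parts of $W$, evaluated at $(v,1)$, eventually satisfy a linear recurrence. Its coefficients can be taken in $C[v]$. Homogenizing, we get a nonzero polynomial whose product with $W$ is a polynomial. By the Wronskian criterion, finitely many of the elements $x^\alpha w$, $x^\alpha$ are linearly dependent over $\CCC$. So $w\in\CCC(x)$.

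(b) Otherwise $x$ satisfies a polynomial equation over $K_{x'}$. The pencil at $x'$ annihilates the coefficients, and it moves $x$ with rank two. By the Wronskian criterion, the monomials in $x$ are dependent over $\CCC$.

(c) The tangent lines form a family of rank three, so they would be generic in an algebraic hypersurface. The conormal of this hypersurface determines the point of contact. But the pair consisting of $x$ and a generic tangent direction has transcendence degree four.
\end{proof}

\section{Reflection in one surface}\label{s:one}

In this section $S$ is curved, $\nu$ is its unit normal at $x$, and $\II$ is its second fundamental form. The reflection in the tangent plane defines an involution $\sigma$ of $E$ over $K_x$.

A tangent vector is a variation of $\ell$, that is, a Jacobi field $J(t)=J(0)+tJ'$ orthogonal to $u$; here $t$ is the distance from $x$. A pencil consists of the fields vanishing at one point, possibly at infinity. The covectors $J\mapsto\eta\cdot J(t_0)$ are called {\it null}, and so are their symplectic duals $(t-t_0)\eta$. Thus a vector is null when $J(0)$ and $J'$ are parallel.

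A {\it complex} is an irreducible algebraic hypersurface in the space of lines. It is {\it special} if it is the complex $\TT(S')$ of tangents to a surface $S'$, or consists of the lines meeting a curve. The conormals of a special complex are null, with $t_0$ at the point of contact.

A {\it form} is a homogeneous polynomial in the Pl\"ucker coordinates. A form of even degree defines an element of $F$ up to squares. The lines through $x$ in a complex, or in the zero set of a form, make up its {\it cone}, a curve in $\PPP^2$ over $K_x$. The map $(x,u)\mapsto\ell$ is unramified where $u\cdot\nu\ne0$. So, away from $u\cdot\nu=0$, cones of complexes are reduced, and their generic lines are generic in the complex.

For algebraic $S$, the extension $\tilde E/F$ is ramified only over $\TT(S)$ and over complexes of lines meeting a curve. Let $f_S$ be the squarefree form representing its discriminant. It is real, and it vanishes on $\TT(S)$ because a generic tangent line has just one double intersection with $S$.

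\subsection{Grazing and asymptotic lines}

Let $\hat E$ be the completion of $E$ along $u\cdot\nu=0$. A nearly tangent line meets the Taylor expansion of $S$ at $x$ in a second point close to $x$. Passing to that point, with the line fixed, is a differential involution $\tau$ of $\hat E$. Write $\hat E=\Bbbk((c))$, where $\tau$ fixes $\Bbbk$ and $\tau c=-c$.

The involution $\sigma$ is also trivial on the residue field, and $\sigma c=-c+O(c^2)$. Hence $\beta=\sigma\tau$ is unipotent: for $w\in\hat E$, the element $\beta^ew$ is polynomial in $e$ modulo any power of $c$. The line $\beta^e\ell$ is obtained from $\ell$ by $|e|$ successive grazing reflections.

\begin{lemma}\label{l:astig}
Extend the valuation of $\hat E$ to a field containing a point $y\in\ell$, and assume that the reductions of $y$ and $x$ differ. If $e\ne0$, the pencil at $y$ is not a pencil of the line $\beta^e\ell$.
\end{lemma}

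\begin{proof}
Take $\tau$-invariant coordinates $(c^2,w)$ on the space of lines. Modulo $c$, the covector $d(c^2)$ is a nonzero multiple of $\nu\cdot J(0)$. A grazing reflection turns the line about $x$ towards $\nu$, so
$$
\beta^e(c,w)=(c+O(c^2),\ w+ecV+O(c^2)),
$$
where $V$ is a nonzero multiple of the Jacobi field $t\nu$. The pencil at $y$ contains a bounded vector with $d(c^2)=1$. Its image is $eV/2c+O(1)$. The pencil also contains a vector with $dc=0$, whose image has the same reduction as the vector itself. So the image plane reduces to the span of two fields vanishing at different points, and this is not a pencil.
\end{proof}

Suppose that $S$ is not a quadric. Its asymptotic directions are not isotropic, since otherwise, by complex conjugation, $S$ would be totally umbilic. A doubly ruled curved surface is a quadric. Hence at most one family of asymptotic curves is straight, and such a family is real.

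Consider the tangent lines to a family that is not straight. They have contact of order exactly three. In an orthonormal frame $u,u^\perp,\nu$, their variations are spanned by
$$
tu^\perp\quad\hbox{and}\quad u^\perp+t(\alpha u^\perp+\alpha'\nu),\qquad \alpha'\neq0 .
$$
These are independent at every $t\ne0$, including $t=\infty$. Consequently:
\begin{quote}
$(*)$ Every point of such a line other than $x$ moves with rank two transversally to the line. The line therefore lies in no special complex other than $\TT(S)$, and its other intersections with an algebraic $S$ are simple.
\end{quote}

Let $S$ be algebraic, and let $t_1,t_2,t_3$ be the three intersections close to $x$ of a nearby line, with $t_1$ corresponding to $x$. Then $\zeta_1=t_2+t_3-2t_1$ and $\zeta_2=(t_2-t_1)(t_3-t_1)$ are local coordinates on $\PPP^2$, and $\zeta_2=0$ is the tangent plane. Give them weights 1 and 2. To leading order, $\sigma(\zeta_1,\zeta_2)=(\zeta_1,-\zeta_2)$. Up to units and squares,
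\begin{equation}\label{model}
f_S=\zeta_1^2-4\zeta_2,\qquad \sigma f_S=\zeta_1^2+4\zeta_2+\dots
\end{equation}
We denote the branch $\zeta_1^2=4\zeta_2$ by $R$. The form $\zeta_1^2+4\zeta_2$ vanishes when $(t_2-t_1)/(t_3-t_1)=-3\pm2\sqrt2$. Both numbers are negative, so the three forms obtained from it by permuting the $t_j$ are pairwise coprime.

\subsection{Invariant cones}

Let $\pi$ be the projection along $u$ onto the tangent plane at $x$.

\begin{lemma}\label{l:berger}
Let $\ell$ touch a curved surface $S'$ at $y\ne x$, with unit normal $\eta$. Suppose that the vector $(t-t_y)\eta$ stays null after the reflection at $x$, as $\ell$ moves along the tangent cone from $x$ to $S'$. Then this branch of the cone lies on a smooth $\sigma$-invariant conic, and its tangent planes lie on the dual conic.
\end{lemma}

\begin{proof}
Differentiate the reflection law, with $|u|=1$. Up to the isometry $\sigma$, the reflection preserves $J(0)$ and adds $2(u\cdot\nu)\,\II(\pi J(0),\pi\,\cdot\,)$ to $J'$. So $\eta$ is an eigenvector of the form $\II(\pi\,\cdot\,,\pi\,\cdot\,)$ on the plane orthogonal to $u$.

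The inverse of this form is the restriction of the symmetric operator $A$ that equals $\II^{-1}$ on the tangent plane and annihilates $\nu$. Hence $A\eta$ is a combination of $\eta$ and $u$. Along the cone, $d\eta$ is nonzero and orthogonal to both $\eta$ and $u$. So $A\eta\cdot\eta$ is constant, and the dual curve lies on a $\sigma$-invariant conic. A dual curve is not a line, so this conic is smooth.
\end{proof}

Reflection is symplectic. The hypothesis of the lemma therefore holds if $\sigma$ takes a component of the cone of $\TT(S')$, other than $u\cdot\nu=0$, into the cone of a special complex.

Call a real squarefree form {\it admissible} if all its components are special, none of them is $\TT(S)$, and one of them is $\TT(S')$ for a curved $S'$. Recall that quadrics are {\it confocal} if their dual equations belong to one family $Q^*(\xi,\xi_0)-\lambda\,\xi^2$. Put
$$
W_x\xi\cdot\xi=Q^*(\xi,-\xi\cdot x).
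$$
The eigenvalues of the symmetric matrix $W_x$ are the elliptic coordinates of $x$.

\begin{lemma}\label{l:conf}
If the cone of an admissible form is $\sigma$-invariant, then $S$ and $S'$ are confocal quadrics.
\end{lemma}

\begin{proof}
By Lemma \ref{l:berger}, the cone of $\TT(S')$ is a union of smooth conics. Suppose that $S'$ is not a quadric. By $(*)$, applied to $S'$, a generic line of its asymptotic family passes through a generic point of $S$. (If $S$ is transcendental, $x$ is simply a generic point of space.) The contact has order three and the curvature is nonzero, so the apparent contour of $S'$ has a cusp there. This is a contradiction.

Thus $S'$ is a quadric. The cone is dual to $W_x$, so $W_x\nu=\lambda\nu$. Differentiating $\lambda=W_x\nu\cdot\nu$ and using $\nu\cdot dx=0$, we get $d\lambda=0$. The tangent planes of $S$ form a two-parameter family satisfying $Q^*-\lambda\xi^2=0$, and biduality finishes the proof.
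\end{proof}

Refraction from index $n$ to index $n'$ requires the square root of
$$
b_\kappa=(u\cdot\nu)^2-\kappa u^2,\qquad \kappa=1-n'^2/n^2\ne0,1 .
$$
The smooth conic $b_\kappa=0$ is the {\it critical cone}. Let $|u|=1$, and let $p$ be the tangential part of $u$. Then $d(u\cdot\nu)=\nu\cdot J'-\II(p,\pi J(0))$. Consequently:
\begin{quote}
$(**)$ The conormal of the hypersurface $b_\kappa=0$ is null only where $p$ is a principal direction.
\end{quote}

\begin{predl}\label{p:one}
Let $S$ be curved and not a quadric. Let $f$ be an admissible form of even degree, or $f=f_S$.

(a) $\sigma f\not\equiv f$ in $E$.

(b) Let $b$ be $\sigma f$ or a nonzero $K_x$-multiple of $b_\kappa$. If $S$ is transcendental, $b$ is not equivalent in $E$ to an element of $F$. If $S$ is algebraic, the conjugates of $b$ are not all equivalent in $\tilde E$.

(c) If $S$ is a cubic, the product of the three conjugates of $\sigma f_S$ is not a square in $\tilde E$.

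(d) Let $S$ be algebraic and refracting, and let $E'$ be the field $E$ of the refracted line. Let $f'$ be $1$ or a form in that line with special components. Then $f_S\,\sigma f_S\not\equiv f'\,\sigma f'$ in $EE'$.
\end{predl}

\begin{proof}
For $f=f_S$, claims (a), (b) and (c) follow from (\ref{model}). For admissible $f$, claim (a) is Lemma \ref{l:conf}.

(d) The product $f_S\,\sigma f_S$ has odd order along $R$, and $EE'/E$ is unramified there. If the claim failed, one of the two branches of refraction would take $R$ into a special complex. Refraction is a fold along $u\cdot\nu=0$, and it takes this hypersurface to the critical cone of the other side. So the image of $R$ is smooth and tangent to the critical hypersurface at points where $p$ is asymptotic. By $(**)$, an asymptotic direction would be principal. This is impossible on a curved surface.

(b) Let $f$ be admissible, and suppose that the claim fails. We first show that, as polynomials in $u$,
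\begin{equation}\label{phi}
b=\varphi\tilde f,\qquad\varphi\in K_x,
\end{equation}
for some form $\tilde f$. For transcendental $S$ this is clear, since both sides can be taken squarefree.

For algebraic $S$, let $\tilde f$ define the union of the complexes swept by the components of $b=0$. None of them is $\TT(S)$. For $b_\kappa$ this follows from $(**)$. For $\sigma f$, Lemma \ref{l:berger} would make such a component $\sigma$-invariant, and then $f$ would vanish on $\TT(S)$. If one of our complexes is unramified in $\tilde E$, the equivalence of the conjugates shows that $b$ vanishes on its whole cone. If it is ramified, it consists of the lines meeting a curve, and its cone is irreducible. This proves (\ref{phi}).

In the critical case we now take $b=b_\kappa$ and put $f=-\kappa u^2$. In both cases $f=\varphi\tilde f$ on the tangent lines of $S$. We claim that $\varphi$ is constant.

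When $x$ moves along an asymptotic curve, the tangent line, to first order, only turns about $x$ in the tangent plane. This does not change $\tilde f/f$. Hence $d\varphi$ vanishes on every asymptotic direction at which $f\neq0$. By $(*)$, it remains to consider $b=\sigma f$ and the direction of a real ruling.

Write $x=x(s)+t\,v(s)$. We may take $\tilde f$ real, and (\ref{phi}) shows that $\varphi\in\RRR((s))(t)$. The tangent plane runs once through the planes containing the ruling as $t$ runs through $\PPP^1$. It is isotropic at two complex conjugate values of $t$.

Suppose that $\varphi$ has a zero or a pole at another value $t_0$. The reflection is regular there, so $f\tilde f$ vanishes on all lines through the corresponding point. By (\ref{phi}), the function $f\tilde f/(u^2)^{\deg f}$ is $\sigma$-invariant. Its restriction to the tangent lines is therefore a nonzero first integral of the geodesics. Geodesics are the curves whose osculating planes contain the normal, so their equation is regular at $t_0$, even if $t_0=\infty$. They cross the curve $t=t_0(s)$ transversally, and the integral must vanish identically. This is a contradiction.

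So the divisor of $\varphi$ on the ruling is supported at the two conjugate points. The two multiplicities are equal and their sum is zero. Thus $\varphi$ is constant along the rulings too, and we may assume that $\varphi=1$.

If $b=b_\kappa$, the form $\tilde f+\kappa u^2$ has the cone $(u\cdot\nu)^2=0$. For transcendental $S$ this contradicts Lemma \ref{l:tr}(c). For algebraic $S$ it is impossible because the cone of $\TT(S)$ contains $R$.

If $b=\sigma f$, then $f-\tilde f$ is odd under $\sigma$. But a nonzero form is $\tau$-invariant, so it has even order along $u\cdot\nu=0$. Hence $\tilde f=f$, contrary to (a).
\end{proof}

\section{The chain of fields of an optical system}\label{s:chain}

We unfold the flat mirrors by reflecting the remainder of the system in them. This preserves $L$, and now $S_1,\dots,S_k$ are curved.

Let $p$ be the tangential momentum at $x$, which is the same on both sides of $S$. Let $Z$ be the field generated over $K_x$ by the pairwise products of the Cartesian components of $p$. It is the fixed field of $\sigma$ in $E$, on either side.

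When $k\ge1$, we call $S_0$ {\it attached} if $S_0$ and $S_1$ are the same algebraic surface, or are confocal quadrics. The same definition applies to $S_{k+1}$ and $S_k$.

\subsection{Blocks of quadrics}

The tangent complex of the member $Q_\lambda$ of a confocal family has the equation
$$
g_\lambda={\rm adj}(W_x-\lambda)\,u\cdot u=0 .
$$
Reflection in any member preserves all the $g_\lambda$, because its normal is an eigenvector of $W_x$. We use the Double Reflection Theorem \cite{CCS,DR}: a line obtained by reflections in two confocal quadrics is also obtained by reflections in the same quadrics in the opposite order, at suitable points. This is an algebraic identity, so it holds for every type of confocal family.

Divide the quadrics of the system, attached ends included, into maximal runs of consecutive confocal ones. A run of spheres is one {\it block}. Any other run is cut into blocks at each of its refractions. Each end of a block is either a line or a point, the point being a refraction or an attached end. The {\it end field} is $F$ in the first case and $Z$ in the second.

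Consider first a nonspherical block, with distinct quadrics $Q_1,\dots,Q_m$. Let $U^+$ be generated by the first oriented line and by $q_i=\sqrt{g_{\lambda_i}}$, where $|u|=1$. The root $q_i$ selects a point of $Q_i$ on the line. The field $U^+$ has the following involutions:
\begin{itemize}
\item $\tau_i$ changes the sign of $q_i$;
\item $\sigma_i$ reflects the line at the selected point of $Q_i$, changes the sign of $q_i$, and fixes the other roots;
\item $\iota$ reverses the line and changes the signs of all roots.
\end{itemize}
The map $\iota$ fixes all points of the block and reverses all momenta.

The group $D_i=\langle\sigma_i,\tau_i\rangle$ is infinite dihedral, and $\beta_i=\sigma_i\tau_i$ is the billiard map of $Q_i$. Different groups $D_i$ commute, by the Double Reflection Theorem; the signs of the roots in that theorem are found by setting one root equal to zero.

The last line of the block is the image of the first under an element of $\prod D_i$. Hence the left end field is the fixed field of $\iota$ and of certain involutions $\gamma_i\in D_i$, one for each $i$. The right end field is the fixed field of $\iota$ and of involutions $\gamma_i'\in D_i$. Such an involution is conjugate to $\sigma_i$ if the end is a point of $Q_i$, and to $\tau_i$ otherwise. Therefore
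\begin{equation}\label{dihedral}
\gamma_i'\gamma_i=\beta_i^{e_i},\qquad e_i\in{\mathbb Z}.
\end{equation}

A spherical block has the same description. Put the origin at the center. The angular momentum $\mathbf m=x\times P$ is conserved. On a sphere of radius $R$ in a medium of index $n$ we have
$$
x/R=(u\times\mathbf m+qu)/\rho,\qquad \rho=nR,\quad q^2=\rho^2-\mathbf m^2 .
$$
So $x/R$ is obtained from $u$ by the rotation about $\mathbf m$ through an angle $\alpha$ with $\cos\alpha=q/\rho$. Let $\rho_i$ be the distinct values of $\rho$ that occur. Let $Q_i$ be the sphere of radius $\rho_i/n$, where $n$ is the index of the first line. Every direction $u$ or $x/R$ in the block comes from the first direction by a rotation through $\sum j_i\alpha_i$ modulo $\pi$, with integer $j_i$. Changing the sign of $q_i$ while fixing this direction rotates the first line through $j_i(2\alpha_i-\pi)$. For $j_i=1$ this is $\sigma_i$. Thus (\ref{dihedral}) holds again.

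In both cases, let $U$ be the fixed field of $\iota$ and of those $\gamma_i$ for which $e_i=0$. It is Galois over both end fields. Over each of them it is generated by the square roots of the forms $g_{\lambda_i}$ with $e_i\neq0$, taken at that end. The block is {\it trivial} if all $e_i=0$.

\begin{lemma}\label{l:red}
To prove Theorem \ref{t1}, it suffices to show that no formally perfect system has $k\ge1$, curved $S_1,\dots,S_k$, distinct consecutive points $x_i\in\Omega^3$, and no trivial block.
\end{lemma}

\begin{proof}
We use induction on $k$. If $k=0$, the equality of the pencils gives $x_1=x_0$. If two consecutive points coincide, we merge them. We omit the merged point if it is interior and the momentum does not change there.

A trivial block has two ends of the same kind. Suppose that they are lines. In the nonspherical case the oriented lines coincide. In the spherical case they have the same $\mathbf m$ and, up to sign, the same direction. They coincide after a transformation $(x,P)\mapsto(rx,P/r)$ of the remainder of the system, where $r$ is real.

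By (\ref{dL}), deleting the block now changes $L$ by a constant. This constant lies in $U^+$ and is odd under $\iota$, so it is zero.

Suppose that the ends are points. In the nonspherical case they coincide, and so do the tangential momenta. In the spherical case they are $x_0$ and $x_{k+1}$, and they are related by a homothety. The optical length of the block is again constant and odd, hence zero. So either we can merge the two points, or the theorem is already proved.
\end{proof}

From now on the system is as in Lemma \ref{l:red}, although perfection is not used until Section \ref{s:proof}.

\subsection{The chain}

Going along the ray, we write down a sequence of differential fields $N_0,\dots,N_r$ in which one of any two neighbors contains the other:
\begin{itemize}
\item a mirror that is not a quadric contributes $F\subset E\supset F'$;
\item a refracting surface that is not a quadric contributes $F\subset E\supset Z\subset E'\supset F'$;
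\item a block contributes its field $U$, placed between its end fields.
\end{itemize}
There is one modification. Suppose that a line joins two points of the same algebraic surface, which is not a quadric. Then we replace $E\supset F\subset E'$ by $E\subset H\supset E'$, where $H=EE'$ is the {\it chord field}.

An attached end that is not a quadric is treated in this way, and the chain ends with its field $E$. At an unattached end, the chain ends with the field of the adjacent line.

A step $N_j\subset N_{j+1}$ is an {\it ascent}, and a step $N_j\supset N_{j+1}$ is a {\it descent}. A step is either transcendental, as in Lemma \ref{l:tr}, or finite. The Galois group of a finite step is symmetric or is a product of groups of order two.

The {\it closure} of a finite step is its Galois closure. The closure of a transcendental step is its larger field. A {\it character} of a finite step is a nonsquare of the smaller field that becomes a square in the closure. Up to squares, the characters are:
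\begin{itemize}
\item $f_S$, for the steps $F\subset E$ and $E\subset H$;
\item a multiple of the critical form $b_\kappa$ of the opposite side, for $Z\subset E$;
\item nonempty products of distinct forms $g_{\lambda_i}$, for a block.
\end{itemize}

If the image is unattached and is not a plane, we append an {\it extra ascent} $F_k\subset K_{x_{k+1}}(u)$ to the chain. Propositions \ref{p:local}(a--c) and Lemma \ref{l:desc} concern the chain without it, and they hold in both directions.

\begin{predl}\label{p:local}
Let $N\subset N'$ be an ascent, and let $b\in N'$ be a character of the next ascent.

(a) If $N'/N$ is transcendental, then $b$ is not equivalent to an element of $N$.

(b) If its group is $\Sym_d$ with $d\ge3$, then the conjugates of $b$ are not all equivalent in the closure.

(c) If $N'/N$ is Galois, there is $\gamma\in{\rm Gal}(N'/N)$ such that $b\,\gamma b$ is not a square in $N'$. Moreover, $b\,\gamma b$ is not equivalent in $N'$ to a character $a$ of the preceding descent, except possibly when $N'$ is the chord field of a cubic and the previous step is an ascent.

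(d) If a descent to $N$ is followed at once by an ascent, possibly the extra one, then their characters are inequivalent in $N$.
\end{predl}

\begin{proof}
Claims (a) and (b) follow from Proposition \ref{p:one}(b). For a chord field, note that the equivalence of two conjugates in $\tilde E$ implies that of all, by double transitivity.

(c) Consider $Z\subset E$, with $S$ not a quadric. The element $b\,\sigma b$ is not a square, by Proposition \ref{p:one}(a). It has even order along the critical cone, which is irreducible and $\sigma$-invariant, whereas $a$ has odd order there.

For the chord field of a cubic, $b\,\gamma b$ is not a square by Proposition \ref{p:one}(b). If the previous step is a descent, then $a=\sigma f_S$. Multiplying the relation $a\equiv b\,\gamma b$ over the cyclic permutations of the three roots would contradict Proposition \ref{p:one}(c).

Now let $N'=U$ belong to a block, and let $e_i\ne0$. Suppose that $\gamma_ib\equiv b$. Since $\gamma_i'$ fixes $b$, the $D_i$-orbit of $b$ is finite modulo squares. View $U^+$ as an extension of the field of the last line. Let $\mathcal D$ be the finite set of complexes above which some element of this orbit has odd order at some valuation.

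The group $D_i$ contains the exchange of the two points of $Q_i$ on the line, and the reflection at either of them. By the first, every component of the cone of a member of $\mathcal D$, at the generic point of $Q_i$, lies under such a valuation. By the second, the union of these cones is $\sigma$-invariant.

If the block ends with a line, then $\mathcal D$ contains some $\TT(S')$ with $S'$ not confocal to $Q_i$. This contradicts Lemma \ref{a:int}(b) of the Appendix. If the block ends with a refraction, we contradict Lemmas \ref{a:int}(a) and \ref{a:ref}(a). Thus $b\,\gamma_ib$ is not a square.

Suppose that $b\,\gamma_ib\equiv a$. If $e_j\neq0$ for some $j\ne i$, then $\gamma_j'$ fixes $b\,\gamma_ib$. So $\gamma_j'a\equiv a$, contrary to what we have just proved, read backwards.

Otherwise $U=N(\sqrt g)$ for a single form $g=g_{\lambda_i}$. Since $g$ is a norm from $U$, so is $a$. If the block begins with a refraction, this is excluded by Lemma \ref{a:ref}(b). If it begins with a line, then $a$ has odd order along some $\TT(S')$ with $S'$ curved and different from $Q_i$. Hence $g$ is a square on $\TT(S')$. But a generic point of $S'$ is not on $Q_i$, and its tangent plane does not touch $Q_i$. So $g$ has two simple zeros among the tangents at this point, a contradiction.

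(d) If $N=F$, a character of the descent has odd order along a complex $\TT(S')$ over which the ascent is unramified. If $N=Z$, use the critical cone, or Lemma \ref{a:ref}(a) for a quadric. If $N=E$, use Proposition \ref{p:one}(a).
\end{proof}

\subsection{Independence}

Let $M_{ij}$ be the compositum of $N_i,\dots,N_j$.

\begin{predl}\label{p:ind}
Let $N_{i-1}\supset N_i$ be a descent and $N_j\subset N_{j+1}$ an ascent, with $i\le j$, and let $\tilde N^-$ and $\tilde N^+$ be their closures. Then the map
$$
\tilde N^-\otimes_{N_i}M_{ij}\otimes_{N_j}\tilde N^+\to\Omega
$$
is injective.
\end{predl}

Call a piece of the chain {\it independent} if this holds for all pairs of steps within it. In such a piece, the closure of each step is linearly disjoint, over its smaller field, from the compositum of the fields lying on that side of the step. We need three lemmas.

\begin{lemma}\label{l:desc}
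Let the piece $N_i,\dots,N_j$ be independent and contain an ascent. Let $b$ be a character of an ascent $N_j\subset N_{j+1}$. Then $b$ is not equivalent in $M_{ij}$ to an element of $N_i$.
\end{lemma}

\begin{proof}
We use induction on $j-i$, in both directions at once. Adjoin the fields of the piece one at a time, from right to left. By independence and Lemma \ref{l:tr}(a), new squares appear only at a finite descent. They are represented by those of its characters that are squares in its larger field. This has two consequences.

\smallskip
(A) {\it If $w\in N_n$, $n\le j$, is a square in $M_{in}$, then in $N_n$ it is a square, or it is equivalent to such a character of the last descent before $N_n$.}

Indeed, consider the descent at which $w$ becomes a square. Just before that, $w$ is equivalent to one of its characters. By the induction hypothesis, read backwards, no other descent lies between this one and $N_n$.

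\smallskip
(B) {\it Let $N_n\subset N_{n+1}$, $n<j$, have closure $\tilde N$ and group $\Sym_d$, $d\ge3$. Let $w\in M_{h,n+1}$, where $i\le h\le n$. If the conjugates of $w$ are equivalent in $M_{in}\tilde N$, then they are equivalent in $M_{hn}\tilde N$.}

Indeed, remove the fields on the left one at a time. At each stage the classes $\gamma w/w$ are represented by elements fixed by $\Sym_d$. So $\gamma\mapsto\gamma w/w$ is a homomorphism. It is trivial on $\Sym_{d-1}$, hence trivial.

\smallskip
Suppose now that $b\equiv b_0\in N_i$. Let $N_m\subset N_{m+1}$ be the last ascent of the piece, so that $b\in N_{m+1}$ and $M_{ij}=M_{i,m+1}$.

If this ascent is transcendental, then $b$ becomes a square after an extension of the base field $N_m$. It therefore does so after an algebraic extension. So $b$ is equivalent to an element of $N_m$, contrary to Proposition \ref{p:local}(a).

If the group is $\Sym_d$, $d\ge3$, then (B) contradicts Proposition \ref{p:local}(b).

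If the ascent is Galois, then $b\,\gamma b$ is a square in $M_{ij}$. Now (A) contradicts Proposition \ref{p:local}(c), unless we are in the exceptional case
$$
N_{m-2}\supset N_{m-1}\subset E\subset H=E(\sqrt f),
$$
where $S$ is a cubic and $f$ is the form $f_S$ of the outgoing line.

In this case $b\,\gamma b\in E$ is a square in $M_{im}$. By (A), it is equivalent in $E$ to a character $a\in N_{m-1}$ with $\sqrt a\in N_{m-2}$. In particular, $N_{m-2}/N_{m-1}$ is Galois. Let a bar denote an automorphism of $N_{m-2}E$ over $E$ that changes the sign of $\sqrt a$. Put
$$
w=b+\gamma b+2\sqrt{b\,\gamma b}\ \in N_{m-2}E .
$$
Then $wb=(b+\sqrt{b\,\gamma b})^2$ and $w\bar w=(b-\gamma b)^2\equiv f$. Replacing $w$ by $wf$ if necessary, we have $w\equiv b_0$ in $M_{im}$.

If $S$ is a mirror, the step $N_{m-1}\subset E$ has group $\Sym_3$. By (B), the conjugates of $w$ are equivalent in the compositum of $N_{m-2}$ and the closure of this step. The same then holds for $\bar w$, and hence for $f$. Applying (B) to $f$, we contradict Proposition \ref{p:local}(b).

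If $S$ refracts, then $w\,\sigma w\in N_{m-2}$ is a square in $M_{i,m-2}$. By (A), it is equivalent to some $f'$, which is $1$ or a form in the incoming line with special components. Multiplying this relation by its bar, we contradict Proposition \ref{p:one}(d).
\end{proof}

The next lemma describes the effect of changing one root.

\begin{lemma}\label{l:fold}
Let a piece of the chain begin with the field of a line $\ell$, and let $N\supset N'$ be its first descent. There is a surface $S$, which is the first surface of the piece or a quadric confocal with it, having the following property. The field $N$ embeds in the algebraic closure $B$ of $\hat E$, and there is a second differential embedding $\gamma:N\to B$ that fixes $N'$ and satisfies $\gamma\ell=\beta^e\ell$, $e\ne0$.
\end{lemma}

\begin{proof}
For a block, take $S=Q_i$ with $e_i\ne0$, and $\gamma=\gamma_i'$. For any other refracting surface take $\gamma=\sigma$. For any other mirror take $\gamma=\sigma\tau\sigma$, which moves the point of reflection along the outgoing line; then $e=2$. If a chord field follows, place its second point at a third intersection of that line with $S$, and keep this point fixed.
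\end{proof}

Let $M'\supset N'$ be a differential field linearly disjoint from $N$ over $N'$. If we place $B$ free from $NM'$ over $N$, then $\gamma$ extends to $NM'$ as the identity on $M'$.

\begin{lemma}\label{l:link}
Proposition \ref{p:ind} holds for two transcendental steps if it holds for all shorter pairs.
\end{lemma}

\begin{proof}
Let $y$ and $y^*$ be the points of the two steps. Let $E_y=N_{i-1}$, let $\ell$ be the line of $F=N_i$, and put $M=M_{ij}$. Each step is linearly disjoint from $M$. If the claim fails, then by Lemma \ref{l:tr}(a) the fields $MK_y$ and $MK_{y^*}$ have the same algebraic closure. We say that $y$ and $y^*$ are {\it linked} over $M$. By Lemma \ref{l:tr}(b) we have $i<j$. Apply Lemma \ref{l:fold} to $N_i,\dots,N_j$, and let $M'$ be the compositum from $N'$ to $N_j$.

{\it Step 1. Copies of $y$.} Let $B_0\supset B$ be any differential field, placed free from $MK_y$ over $N$. Extend $\gamma$ by the identity on $M'K_{y^*}$, and then to the algebraic closure. Both $y$ and $\gamma y$ are linked with $y^*$ over $B_1=B_0M'$. Moreover, $\gamma y$ is a copy of $y$ on the line $\beta^e\ell$, and its field is free from $B_1$ over the field of that line.

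By Lemma \ref{l:tr}(a), such a free compositum is unique. Since $\beta$ extends to an automorphism of $B$, we can repeat the construction with $B_1$, $\beta^e\ell$ and $\gamma y$. For every $m\ge1$ we obtain a differential field $B_m\supset B$, free from $E_y$ over $F$, and a copy $y_m$ of $y$ on $\beta^{me}\ell$ that is linked with $y$ over $B_m$.

{\it Step 2. Let $\ell$ become tangent at $y$.} By Lemma \ref{l:tr}(c), we can write $\hat E_y=\Bbbk_y((\sqrt\Delta))$, where $F\subset\Bbbk_y$ and the involution $\tau_y$ changes the sign of $\sqrt\Delta$. The partial derivatives with respect to $\ell$ have at most simple poles in $\sqrt\Delta$ and commute with $\tau_y$. So they preserve $\Bbbk_y[[\Delta]]$. The reduction $\theta$ of $d\Delta$ is a nonzero multiple of $\eta\cdot J(t_y)$, where $\eta$ is the normal at $y$.

Let $\Bbbk^*$ be the algebraic closure of a free compositum of $\Bbbk_y$ and $B_m$ over $F$, chosen compatibly for all $m$. Then $y_m$ is a Puiseux series in $\Delta$ over $\Bbbk^*$. It has a fractional exponent. Otherwise $\tau_y$ would fix $B_mK_{y_m}$, and $\tau_yy$ would be algebraic over $B_mE_y$. By freeness it would be algebraic over $E_y$, which the proof of Lemma \ref{l:tr}(b) excludes.

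Substitute the series into equation (\ref{shock}) for the line $\beta^{me}\ell$. If $t$ is bounded, with reduction $\bar t$, the lowest fractional power gives
$$
\theta(\partial/\partial v_1-\bar t\,\partial/\partial z_1)=\theta(\partial/\partial v_2-\bar t\,\partial/\partial z_2)=0 .
$$
If $t$ is unbounded, the lowest power gives $\theta(\partial/\partial z_1)=\theta(\partial/\partial z_2)=0$. In both cases $\theta$ annihilates a pencil. So $\theta$ is null for $\beta^{me}\ell$.

The condition that $\theta$ be null for $\beta^n\ell$ is a quadratic equation in $\theta$. Its coefficients lie in $\hat E$ and are polynomial in $n$ modulo any power of $c$. Expanding the products of the components of $\theta$ in a basis over $\hat E$, we get equations in $\hat E$ of the same kind. They hold for infinitely many $n$, and therefore for $n=1$.

{\it Step 3. The surface of $y$ is algebraic.} We work in the residue field. The vectors in $\ker\theta$ act on it, and those in the pencil at $x\in S$ move $\ell$ along the tangent cone from $x$. Here $x\ne y$, by freeness or because $S$ is algebraic. So Lemma \ref{l:berger} applies.

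The surface of $y$ is curved, and its Taylor expansion at $y$ has a smooth dual germ $\Sigma$, defined over $K_y$. We have found a conic on $\Sigma$ through its base point. The tangent direction of this conic corresponds to $\ell$, so it is transcendental over $K_y$.

By specialization, $\Sigma$ contains a one-parameter algebraic family of conics through the base point, with varying tangents. They lie on an algebraic surface. Its equation vanishes on infinitely many branches in $\Sigma$, hence on $\Sigma$. By the Wronskian criterion, the tangent plane at $y$ satisfies an equation over $\CCC$. By biduality so does $y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ind}]
We use induction on $j-i$. By the induction hypothesis, each of $\tilde N^\pm$ is linearly disjoint from $M_{ij}$. If both steps are transcendental, apply Lemma \ref{l:link}. If exactly one is, apply Lemma \ref{l:tr}(a).

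Let both be finite. If the claim fails, the Galois extensions $\tilde N^\pm M_{ij}$ of $M_{ij}$ intersect nontrivially. Every nontrivial quotient of their groups has a quotient of order two. So $a\equiv b$ in $M_{ij}$, for some characters $a$ and $b$ of the two steps.

For $i=j$ this contradicts Proposition \ref{p:local}(d). If a descent lies between the steps, it contradicts Lemma \ref{l:desc} for $a$, read backwards. If only ascents lie between them, then the last step is not the extra one, and we contradict Lemma \ref{l:desc} for $b$.
\end{proof}

\section{Proof of the Imaging Theorem}\label{s:proof}

Suppose that a system as in Lemma \ref{l:red} is formally perfect. Its chain contains a descent; let $N\supset N'$ be the first one. Let $M'$ be the compositum of $N'$ and all later fields, the extra ascent included. By Proposition \ref{p:ind}, the fields $N$ and $M'$ are linearly disjoint over $N'$.

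The plane
$$
\Pi=\ker dx_0=\ker dx_{k+1}
$$
is defined over $M'$. It is therefore unchanged when we replace $N$ by a conjugate over $N'$. We show that this is impossible.

(i) {\it The object is not attached.} Apply Lemma \ref{l:fold} to the first line $\ell$. The plane $\Pi$ is the pencil of $\ell$ at $x_0$, so it is also a pencil of $\gamma\ell=\beta^e\ell$. This contradicts Lemma \ref{l:astig}, provided that the valuation of $B$ can be extended so that $x_0$ does not reduce to the grazing point $x\in S$.

If $S_0$ is algebraic, any extension will do, because the generic point of $S$ does not lie on $S_0$. If $S_0$ is transcendental, then $x_0$ is transcendental over $N$. This is clear when $N$ is algebraic over $F$, and it follows from Lemma \ref{l:tr}(b) otherwise. So $x_0$ is transcendental over $B$, and we may give it a generic reduction on the line.

(ii) {\it The object is attached and is not a quadric.} Then $N$ is a chord field. A conjugation over $N'$ fixes $\ell$ and moves $x_0$ to another point of $\ell$. But different points have different pencils.

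(iii) {\it The object is an attached quadric.} Then $N=U$ is the field of a block, and $x_0\in U^3$. Choose $i$ with $e_i\neq0$. The plane $\Pi$ is invariant under $\gamma_i$ and $\gamma_i'$, so it annihilates $w=\beta_i^{e_i}x_0-x_0$. Since $U^+$ is algebraic over $K_{x_0}(u)$, the components of $w$ are algebraic over $K_{x_0}$.

The valuation $q_i=0$ is trivial on $K_{x_0}$, hence on its algebraic closure. On the other hand, $w$ has order exactly one. Indeed, a grazing reflection displaces $x_0$ by the first order in $q_i$: along the chord if $Q_i=S_0$, and by turning the line about another point if $Q_i\ne S_0$.

This contradiction proves Theorem \ref{t1}. \qed

\subsection{Further results}

In both corollaries the surfaces satisfy the assumption of Theorem \ref{t1}.

\begin{corollary}
No system images the plane at infinity perfectly onto a surface in $\RRR^3$, whether the image is real or virtual. If a system takes the parallel beams of an open set of rays to parallel beams, then it acts on the lines as a similarity, to infinite order at each ray. In particular, its angular magnification is one.
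\end{corollary}

\begin{proof}
The plane at infinity is an unattached algebraic end, and Lemma \ref{l:astig} allows points at infinity. So the above proof applies, and the operations of Lemma \ref{l:red} must lead to $k=0$. Then the second end is at infinity too. In that case the operations change the map of lines only by similarities.
\end{proof}

\begin{corollary}
For a given cyclic sequence of reflecting and refracting surfaces, the periodic real rays have measure zero.
\end{corollary}

\begin{proof}
Cut the rays by a transverse plane. At a density point of the set of periodic rays, the return map agrees with the identity to infinite order. So the plane is imaged onto itself formally perfectly, with $L>0$.
\end{proof}

\section{Open questions}\label{s:open}

Our argument does not apply to flat refracting faces, since Proposition \ref{p:one}(a) fails when the face is a plane of symmetry of the next surface. Cylinders and cones cause similar coincidences.

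\begin{question}
Does Theorem \ref{t1}(a) hold without any assumption on the curvature?
\end{question}

\begin{question}
To what order can all aberrations along a real ray be corrected by $k$ surfaces?
\end{question}

\begin{question}
Does the theorem hold in the plane, and in dimensions greater than three?
\end{question}

\section*{Appendix}

We prove the two facts about quadrics that were used in Proposition \ref{p:local}.

\begin{lemma}\label{a:int}
Let $f$ be a form whose cone at the generic point of a quadric $Q$ is $\sigma$-invariant. Let $D\neq\{u^2=0\}$ be a component of $f=0$.

(a) If $Q$ is not a sphere, the functions $g_\lambda/u^2$, $\lambda\in\CCC$, generate a field of transcendence degree at most one on $D$.

(b) If $D=\TT(S')$ with $S'$ curved, then $S'$ is confocal with $Q$.
\end{lemma}

\begin{proof}
The function $I=f^2/(u^2)^{\deg f}$ is a rational integral of the billiard in $Q$, and it vanishes on $D$.

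(a) The $g_\lambda/u^2$ give two independent integrals. It suffices to show that $I$ is algebraic over them, since then the valuation of $D$ is nontrivial on the field they generate.

We use Ziglin's lemma \cite{Zi}: given $m$ algebraically independent rational functions and a smooth subvariety, there are $m$ polynomials in these functions whose lowest order terms along the subvariety are algebraically independent. Three independent billiard integrals would give, along $\TT(Q)$, two independent rational integrals of the geodesics of $Q$. Along a generic complex ruling, which is a nonisotropic geodesic, these would give two independent algebraic integrals of the Jacobi equation. So all its solutions would be algebraic.

The variation of the ruling is $Y=Y_0+tY_1$, with $Y_0$ and $Y_1$ independent. Two solutions are $\sqrt{Y^2}$ and $\sqrt{Y^2}\int dt/Y^2$. The polynomial $Y^2$ has a simple root, so the second solution is not algebraic.

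(b) Let $Q$ be a sphere. The billiard map rotates a line about $\mathbf m$ through a nonconstant angle depending on $\mathbf m$. Hence $I$, and with it $D$, is invariant under all such rotations. So the cone of $D$ is $\sigma$-invariant, and either $S'=Q$ or Lemma \ref{l:conf} applies.

Otherwise let $\lambda,\mu$ be the two parameters for which $g_\lambda=g_\mu=0$ on a generic line of $D$. They are the eigenvalues of $W_x$ restricted to the plane orthogonal to $u$. They are distinct, because at a real point off the focal curves they coincide for only finitely many real directions.

Suppose that neither is constant on $D$. By (a), the conormal of $D$ is a combination of $d\lambda$ and $d\mu$ with nonzero coefficients. These are null covectors, with orthogonal normals $\eta$. Their combination is null only if the points of contact with $Q_\lambda$, $Q_\mu$ and $S'$ coincide. Then $u$ is an eigenvector of $W$ at that point, which is false for a generic tangent of $S'$. So one of the parameters is constant, and $S'$ is the corresponding quadric.
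\end{proof}

Let $Q=Q_0$ be nonspherical. Let $0,\lambda_2,\lambda_3$ be the elliptic coordinates of $x\in Q$, and let $p_2,p_3$ be the components of $p$ in the eigenframe of $W_x$. In a medium of index $n$, the value of $g_\lambda$ on the momentum is
$$
G^n_\lambda=(\lambda_2-\lambda)H^n_\lambda-\lambda_2(\lambda_3-\lambda)p_2^2,\qquad H_\lambda^n=n^2(\lambda_3-\lambda)-\lambda_3p_3^2 .
$$
The corresponding character in $Z$ is $G^n_\lambda$ times the square of a Cartesian component of $p$; we omit this factor. Note that
\begin{equation}\label{GG}
G_\mu^n-G_\mu^{n'}=(n^2-n'^2)(\lambda_2-\mu)(\lambda_3-\mu).
\end{equation}
Below, all parameters $\lambda,\mu$ belong to nondegenerate quadrics.

\begin{lemma}\label{a:ref}
Let $n\neq n'$, and let $b$ be a nonempty product of distinct $G^{n'}_\mu$.

(a) In the medium $n$, the element $b$ has odd order along a curve of directions on which the $g_\lambda/u^2$ generate a field of transcendence degree two over $\CCC$.

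(b) The element $b$ is not a norm from $Z(\sqrt{G^n_\lambda})$.
\end{lemma}

\begin{proof}
(a) The curves $G_\mu^{n'}=0$ in the $p$-plane are smooth conics, distinct from one another and from $p^2=n^2$. So $b$ has odd order along any component of the preimage of one of them. On this component, by (\ref{GG}), $g_\mu/u^2$ is a nonconstant element of $K_x$. The functions $g_\lambda/u^2$ determine the squares of the components of $u/|u|$ in the eigenframe. Hence they are not all algebraic over $K_x$.

(b) If $\lambda=0$ and $b=G_0^{n'}$, the extension is $E$. Then $b$ has odd order along the irreducible $\sigma$-invariant critical cone, so it is not a norm.

In the other cases we may enlarge $Z$ by adjoining $p$ and the eigenframe. If $b$ were a norm, each of $b$ and $G^n_\lambda$ would be a square on any divisor where it is a unit and the other has odd order. By symmetry, it suffices to show that $G_\lambda^n$ is not a square on $G^{n'}_\mu=0$ when $\mu\ne0$.

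This divisor is smooth at a generic point of the locus $\lambda_2=\mu$, $p_2=0$, and $p_2$ is a local equation of this locus in it. There $\lambda_3\neq0,\lambda,\mu$. (For a quadric of revolution, $\lambda_3$ is the constant parameter of a degenerate member.) If $\lambda\ne\mu$, then $G^n_\lambda$ restricts to $(\mu-\lambda)H^n_\lambda$. If $\lambda=\mu$, then (\ref{GG}) shows that its leading term is
$$
(n^2-n'^2)\,\mu(\lambda_3-\mu)^2\,p_2^2/H_\mu^{n'} .
$$
Neither is a square, since $H^n_\lambda$ and $H^{n'}_\mu$ have simple zeros as polynomials in $p_3$.
\end{proof}

\end{document}
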